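\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\Lie}{\mathrm{Lie}}
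\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\dd}{\mathrm{d}}

\title{The renormalization group flow of the nonlinear sigma model\\ is a gradient flow at all orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the two-dimensional nonlinear sigma model whose target carries a Riemannian metric $G$ and a closed three-form $H$. Within the functional formalism of Euclidean algebraic quantum field theory, first we renormalize the model at all orders,  covariantly with respect to the worldsheet and to the target. Subsequently we prove that, modulo diffeomorphisms, its beta function is a gradient. The potential is a local functional of $G$, $H$ and a measure, whose leading term is Perelman's $\mathcal{F}$-functional. The metric is a local and symmetric deformation of the $L^2$ product. As a consequence, on a closed target, Perelman's entropy $\lambda$ extends to a quantity which is monotone along the renormalization group flow at every loop order. All statements hold in the sense of formal power series.
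\end{abstract}

\section{Introduction}

Algebraic quantum field theory describes a model through its local observables, with no reference to a preferred state. This has made it possible to renormalize interacting fields on curved backgrounds \cite{BF00,HW02}, and to read the renormalization group as the response of a theory to a rescaling of the metric \cite{HW03,BDF09}. Dappiaggi, Drago and Rinaldi \cite{DDR20} developed the Riemannian version of this framework, in which Wick polynomials are multiplied by a commutative E-product built from the parametrices of an elliptic operator. Among their motivations is the nonlinear sigma model, whose fields are maps from a surface to a Riemannian manifold $(X,G)$. Friedan \cite{Fri85} found that the first term of its renormalization group flow is the Ricci flow of $G$, and \cite{CDDR20} establishes this in the algebraic framework.

The Ricci flow is a gradient flow \cite{Per02}, and the same is true in the presence of a closed three-form $H$ \cite{OSW06}. If the measure $m=e^{-f}\mu_G$ is kept fixed, the functional
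\begin{equation}\label{F0}
\cF_0=\int_X\Big(R+|\nabla f|^2-\tfrac1{12}|H|^2\Big)\,\dd m ,
\end{equation}
which is also the low energy string action \cite{CFMP85}, has first variation
\begin{equation}\label{dF0}
\delta_h\cF_0=-\int_X h^{ij}\Big(R_{ij}+\nabla_i\nabla_jf-\tfrac14H_{ikl}H_j{}^{kl}-\tfrac12(\nabla^k-\nabla^kf)H_{kij}\Big)\dd m .
\end{equation}
The bracket is the one-loop beta function, up to a diffeomorphism. Yet the beta function is an infinite series, and it has long been asked whether the whole series is a gradient.

Tseytlin proposed candidates for the potential \cite{Tse87,Tse88} and a generalization of Perelman's entropy to all orders \cite{Tse07}. Osborn \cite{Osb88,Osb91} and Friedan and Konechny \cite{FK10} obtained, by physical arguments, formulae of the type $\delta\cF=\kappa\beta$, where $\kappa$ has an antisymmetric part which is not known to vanish. A gradient flow requires a symmetric $\kappa$. This is, for instance, what forces the critical exponents to be real. The problem was examined at two loops in \cite{OSW07}. On the mathematical side, covariant perturbative quantizations of the model were constructed in \cite{Ngu16,GL18}, where the flow is identified at one loop.

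In this paper we prove that Equation \eqref{dF0} extends to all orders, with a local potential and a local, symmetric $\kappa$. The precise statement is Theorem \ref{main}.

The mechanism is the Ward identity for conformal vector fields on a round sphere, differentiated along a first spherical harmonic. This idea is not ours. Its one-dimensional version is the gradient formula for the boundary entropy \cite{FK04}, and the use of the scale derivative of the sphere partition function as an action is due to Tseytlin \cite{Tse88}. Very recently, symmetric gradient formulae at all orders were derived from the local renormalization group for models such as multiscalar $\phi^4$ theory \cite{Ree26a,Ree26b,BPS26}, and the first harmonic on the sphere is the main tool of \cite{Ree26b}. To the best of our knowledge the sigma model is not covered by these works.

The sigma model presents two further difficulties. First, the Ward identities have to be proved, for couplings which depend on the point of the worldsheet and in a prescription which is covariant under diffeomorphisms of the target. We do so by constructing an explicit E-product and then removing its anomalies. Second, the dilaton transforms inhomogeneously under a change of the worldsheet metric, and the inhomogeneous terms spoil the symmetry of $\kappa$. We trade the dilaton for its conjugate variable, the renormalized law of the field at one point, which transforms linearly. This law turns out to be Perelman's measure $m$.

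\medskip

The plan is the following. In Section \ref{Setting} we fix the notation and state the main theorem. In Section \ref{Eproduct} we construct the E-product, and in Section \ref{Ward} we prove its anomalous Ward identities. In Section \ref{Covariance} we restore covariance on the target and define the beta function. Section \ref{Gradient} contains the proof of the gradient formula, whose consequences are drawn in Section \ref{Entropy}. Two classical tools are recalled in the appendices.

\subsection{General Setting}\label{Setting}

Let $X$ be a smooth manifold of dimension $N\geq2$. A \emph{background} consists of a Riemannian metric $G$, a closed three-form $H$ and a smooth positive density $m=e^{-f}\mu_G$. Locally $H=\dd B$, and we collect $G$ and $B$ in the tensor $e_{ij}=G_{ij}+B_{ij}$. A variation of $e$ is a section $h$ of $T^*X\otimes T^*X$, whose symmetric part is added to $G$ and whose antisymmetric part is added to $B$. We set $\langle h,h'\rangle=h_{ij}h'^{ij}$. Variations of the form $\Lie_WG+\iota_WH+\dd\Lambda$, with $W$ a vector field and $\Lambda$ a one-form, are called \emph{pure gauge}.

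A tensor is \emph{natural} if it is a universal finite linear combination of contractions of $G^{\pm1}$, of the curvature, of $H$, of $\nabla f$ and of their covariant derivatives. Natural differential operators are defined in the same way. A formal power series in the loop parameter $\hbar$, also known as $\alpha'$, is natural if all its coefficients are. The beta function $\beta(G,H)$ of the sigma model, see Definition \ref{beta}, is a natural series of two-tensors.

\begin{theorem}\label{main}
There exist natural series of scalars $\mathsf F$, of vector fields $W$ and of differential operators $\kappa$ on $T^*X\otimes T^*X$, with
\[
\mathsf F=R+|\nabla f|^2-\tfrac1{12}|H|^2+O(\hbar),\qquad W=\tfrac\hbar2\nabla f+O(\hbar^2),\qquad \kappa=\Id+O(\hbar),
\]
such that the following holds for every background on every closed $N$-manifold. The operator $\kappa$ is symmetric with respect to $\int_X\langle\cdot,\cdot\rangle\dd m$. Setting
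\[
\cF=\int_X\mathsf F\,\dd m,\qquad \sB=\beta+\Lie_WG+\iota_WH,
\]
one has, for every variation $h$ of $e$ at fixed $m$,
\begin{equation}\label{gradient}
\hbar\,\delta_h\cF=-\int_X\langle h,\kappa\,\sB\rangle\,\dd m .
\end{equation}
In addition $\beta_{ij}=\hbar\big(R_{ij}-\frac14H_{ikl}H_j{}^{kl}-\frac12\nabla^kH_{kij}\big)+O(\hbar^2)$.
\end{theorem}

Equation \eqref{gradient} amounts to an identity between natural tensors. Hence it also holds on non-compact manifolds if $h$ has compact support. For the same reason it suffices to prove it for formal perturbations of a flat torus, see Lemma \ref{natural}. We make no claim about convergence.

\section{The E-Product on the Riemann Sphere}\label{Eproduct}

Let $\Sigma$ be the Riemann sphere and let $g$ be a metric in its conformal class. A \emph{chart} is a M\"obius coordinate $x\in\mathbb C$ on the complement of a point. In a chart we write $g=e^{2\tau}|\dd x|^2$, and $\partial,\bar\partial$ are the complex derivatives. For two one-forms, $a\cdot b=g^{-1}(a,b)\mu_g$ is a conformally invariant density. The fields are maps $\varphi\in C^\infty(\Sigma;\R^N)$.

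\begin{definition}
A \emph{Lagrangian} is a triple $L=(e,A,U)$ of functions $e_{ij}$, one-forms $A_i$ and a density $U$ on $\Sigma$, all complex valued and depending smoothly on $y\in\R^N$. Its action is
\begin{equation}\label{action}
\cS(\varphi)=\int_\Sigma\Big(\frac1\pi e_{ij}(x,\varphi)\,\partial\varphi^i\bar\partial\varphi^j\,\dd^2x+A_i(x,\varphi)\cdot\dd\varphi^i+U(x,\varphi)\Big).
\end{equation}
We call $\cV$ the space of these functionals. Supports always refer to the variable $x$.
\end{definition}

The first term of \eqref{action} equals $\frac1{4\pi}G_{ij}\dd\varphi^i\cdot\dd\varphi^j+\frac{\mathrm i}{2\pi}\varphi^*B$. The sigma model corresponds to $A=0$ and to a real, $x$-independent $e$. The other couplings serve as sources. The free action is $\cS_0=\frac12\int\varphi\cdot E\varphi$, where $E=-\Box/2\pi$ maps functions to densities, and we write $\cS=\cS_0+V$.

We also use two kinds of \emph{parameters}, namely functions $\sigma(x)$ and target vector fields $Y(x,y)$. Taylor coefficients are always taken at $y=0$ and are regarded as fields on $\Sigma$. They carry two gradings.
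\begin{itemize}
\item The \emph{dimension} is $0$, $1$, $2$ for the coefficients of $e$, $A$, $U$ respectively. It is $0$ for $\tau$ and for the parameters, and each derivative in $x$ adds one.
\item The \emph{weight} is $p-2$ for a coefficient which multiplies $p$ factors of $\varphi$ in \eqref{action}. It is $p-1$ for the coefficient of order $p$ of $Y$.
\end{itemize}
By \emph{the symmetries} we mean the M\"obius maps and the reflection $x\mapsto\bar x$ (acting also on $g$), the group $O(N)$, complex conjugation, and the rescalings $\cS(\varphi)\mapsto\rho^{-2}\cS(\rho\varphi)$, $\hbar\mapsto\rho^{-2}\hbar$. Notice that the reflection changes the sign of $B$.

The function $q_g(x,x')=e^{\tau(x)+\tau(x')}|x-x'|^2$ does not depend on the chart. The kernel $P_g=-\frac12\log q_g$ satisfies
\begin{equation}\label{Pg}
E_xP_g(x,x')=\delta(x,x')+k_g(x),\qquad k_g=-\frac{R_g\mu_g}{8\pi},\qquad\int_\Sigma k_g=-1 .
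\end{equation}
A \emph{parametrix} is a symmetric kernel $P$ such that $P-P_g$ is smooth. For functionals supported in a chart we also use the fundamental solution $P_0=-\frac12\log|x-x'|^2$. As in \cite{DDR20}, we set
\[
F\cdot_PF'=\sum_{n\geq0}\frac{\hbar^n}{n!}\big\langle F^{(n)},P^{\otimes n}F'^{(n)}\big\rangle,\qquad \Upsilon_wF=\tfrac12\big\langle w,F^{(2)}\big\rangle .
\]
The product is defined if the supports are disjoint or if one factor is linear. The map $\exp(\hbar\Upsilon_{P'-P})$ intertwines $\cdot_P$ and $\cdot_{P'}$. A family of functionals $F_P$ is \emph{equivariant} if $F_{P'}=\exp(\hbar\Upsilon_{P'-P})F_P$.

\begin{definition}\label{T}
For $V_1,\dots,V_n\in\cV$ the \emph{E-product} is the equivariant family
\[
\sT^g_{n,P}(V_1,\dots,V_n)=\exp(\hbar\Upsilon_{P-P_g})\sum_\Gamma\frac{\hbar^{|\Gamma|}}{\Gamma!}\,\ev\Big\langle\bigotimes_{a\in\Gamma}P_g\,q_g^{s_a},\ \bigotimes_{i=1}^nV_i^{(d_i)}\Big\rangle .
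\]
Here $\Gamma$ runs over the multigraphs on $\{1,\dots,n\}$ with no edge from a vertex to itself, $|\Gamma|$ is the number of edges $a$, $d_i$ is the degree of the vertex $i$, and $\Gamma!$ is the product of the factorials of the edge multiplicities. The pairing is defined for large $\operatorname{Re}s_a$ and continued meromorphically. The map $\ev$ is the evaluator at $s=0$ of Appendix \ref{Evaluator}.
\end{definition}

We shall use the formal series
\[
\sS_P(V)=\sum_n\frac{(-\hbar)^{-n}}{n!}\sT_{n,P}(V,\dots,V),\qquad
\sS_P(V;F)=-\hbar\,\dd\sS_P(V)[F].
\]

\begin{definition}
Let $u$ be a number which depends on $\tau$, and multilinearly on some Lagrangians and parameters compactly supported in a chart. We call $u$ \emph{admissible} if, at each order in $\hbar$, it is a finite sum of terms $\langle u_r,f_1\otimes\dots\otimes f_n\otimes\tau^{\otimes r}\rangle$ with the following properties.
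\begin{itemize}
\item The $f_i$ are Taylor coefficients, one for each argument, and $u_r$ is a translation invariant distribution.
\item On the support of $u_r$, each argument of $\tau$ coincides with the argument of some $f_i$.
\item If the $f_i$ and the function $\tau$ are pulled back by $x\mapsto\rho x$, the term is a polynomial in $\log\rho$.
\end{itemize}
\end{definition}

\begin{lemma}\label{diagonal}
If an admissible $u$ vanishes whenever the supports of its arguments have no common point, then it is the integral of a differential polynomial of dimension two. If $u$ is also M\"obius covariant, it does not change when $g$ is multiplied by a constant.
\end{lemma}

\begin{proof}
After symmetrization in $\tau$, each $u_r$ is translation invariant and supported on the thin diagonal, so it is a differential operator with constant coefficients. A monomial of dimension $d$ scales as $\rho^{d-2}$, hence only $d=2$ can occur. In particular $u$ is invariant under the pull-back above. The M\"obius map $x\mapsto\rho x$ acts in the same way, except that it also adds $\log\rho$ to $\tau$. The second statement follows.
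\end{proof}

\begin{proposition}\label{properties}
The E-product is symmetric and multilinear, it commutes with the symmetries, and it has the following properties.
\begin{enumerate}
\item It is field independent: $\sT_P(V_1,\dots,V_n)(\varphi)=\sT_P\big(V_1(\varphi+\cdot),\dots,V_n(\varphi+\cdot)\big)(0)$. For $P=P_0$ the value at $\varphi=0$ is admissible.
\item If two groups of arguments have disjoint supports, $\sT_P(V_I,V_J)=\sT_P(V_I)\cdot_P\sT_P(V_J)$.
\item If $\ell$ is linear, $\sT_P(V_1,\dots,V_n,\ell)=\sT_P(V_1,\dots,V_n)\cdot_P\ell$.
\item The series $-\hbar\log\sS_P(V)$ contains no negative power of $\hbar$, and its term of order zero does not depend on $g$. Moreover
\begin{equation}\label{tree}
\frac{\sS_P(V;F)(\varphi)}{\sS_P(V)(\varphi)}=F(\varphi_V)+O(\hbar),\qquad\text{where}\quad\varphi_V=\varphi-PV'(\varphi_V).
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
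Covariance and field independence are evident from Definition \ref{T}. In a chart an edge carries $-\frac12\partial_s\big(e^{s(\tau(x)+\tau(x'))}|x-x'|^{2s}\big)$, while $P_0-P_g=\frac12(\tau(x)+\tau(x'))$. Since $\ev$ involves finitely many Taylor coefficients in $s$, the result is a polynomial in $\tau$ evaluated at the vertices. Before the derivatives $\partial_s$ are taken, a dilation multiplies an amplitude by $\rho^{-2\sum s_a}$, which becomes a polynomial in $\log\rho$. This proves (1).

In (2), the edges joining the two groups carry smooth kernels which are holomorphic in their own variables $s_a$. The claim follows from the multiplicativity of $\ev$.

Convolution with $P_gq_g^s$ maps smooth densities to smooth functions, holomorphically near $s=0$. Hence an edge which ends in a leaf can be evaluated at $s=0$. This gives (3), and it shows that trees are not affected by the regularization.

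By multiplicativity, $\log\sS_P(V)$ is the sum over connected graphs, and a graph with $l$ independent cycles comes with $\hbar^{l-1}$. The sum over trees is the stationary value of the classical action, which yields (4).
\end{proof}

We introduce two partition functions:
\begin{equation}\label{Z}
Z^g(\cS)=\int_{\R^N/\mathbb Z^N}\sS^g_{P_g}(V)(\varphi\equiv y)\,\dd y,\qquad Z_0^g(\cS)=\sS^g_{P_0}(V)(0).
\end{equation}
The first is defined for Lagrangians which are periodic in $y$. It is the partition function on the sphere, divided by that of the free field. The second is defined when $V$ has compact support in a chart, and we use it to test local identities. Whenever we apply $Z^g$ or $Z_0^g$, the parameters are understood to be periodic or compactly supported accordingly.

\section{Anomalous Ward Identities}\label{Ward}

In this section we compute how \eqref{Z} responds to a Weyl rescaling of $g$ and to a change of variables on the target. The argument is that of the main theorem of renormalization and of the anomalous master Ward identity \cite{HW03,BDF09,BD08}.

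We write $\partial_\sigma$ for the derivative along $g\mapsto e^{2\epsilon\sigma}g$ at $\epsilon=0$, and we set
\[
\delta_Y\cS(\varphi)=\int_\Sigma Y(x,\varphi(x))\cdot\cS'(\varphi)(x).
\]
We regard $\delta_Y$ as a vector field on $\cV$ and fix the sign of the bracket so that $[\delta_Y,\delta_{Y'}]=\delta_{[Y,Y']}$. We call $Y$ a \emph{translation} if it does not depend on $y$, and a \emph{constant rotation} if $Y=cy$ for a fixed $c\in\mathfrak{so}(N)$.

\begin{definition}\label{local}
A \emph{local vector field} assigns to $g$ and $\cS$ an element $w(\cS)\in\cV$. It is a formal power series in $\hbar$ and in $e-\delta$, and it may depend linearly on some parameters. We require that:
\begin{itemize}
\item[(i)] $w(\cS)(\varphi)=w(\cS(\varphi+\cdot))(0)$, where the parameters $Y$ are shifted as well;
\item[(ii)] $w(\cS)(0)$ depends only on the functional $\cS$ modulo constants, and in each chart it is the integral of a differential polynomial of dimension two in $\tau$ and in the Taylor coefficients;
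\item[(iii)] $w$ commutes with the symmetries.
\end{itemize}
\end{definition}

By (iii), the coefficient of $\hbar^n$ in $w(\cS)(0)$ has weight $2n-2$. Hence it involves finitely many Taylor coefficients, and it is polynomial in all of them except $e(x,0)$. As in Lemma \ref{diagonal}, $w$ is unchanged under constant rescalings of $g$. Local vector fields are closed under commutators, under $\partial_\sigma$, and under pull-back by maps $\Id+w$ with $w=O(\hbar)$ local.

Conversely, a value at $\varphi=0$ which obeys (ii) and (iii) defines an element of $\cV$ through (i). Indeed, by covariance under rotations of the chart, the only terms with two derivatives of $\varphi$ are $\partial\varphi^i\bar\partial\varphi^j$ and $\partial\bar\partial\varphi^i$, and the latter can be integrated by parts.

\begin{lemma}\label{insertion}
Let $K_{n,P}(\eta;V_1,\dots,V_n)$, $n\geq0$, be equivariant functionals which commute with the symmetries. Assume that they are linear in a parameter $\eta$, and symmetric and multilinear in the $V_i$. Assume that in each chart, for $P=P_0$,
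\begin{itemize}
\item[(a)] they are field independent and their value at $\varphi=0$ is admissible;
\item[(b)] $K(\eta;V_I,V_J)=K(\eta;V_I)\cdot_P\sT(V_J)$ if the supports of the $V_J$ are disjoint from those of $\eta$ and of the $V_I$.
\end{itemize}
Then there is a unique formal series $w(\eta;V)\in\cV$ such that
\[
\sum_n\frac{(-\hbar)^{-n}}{n!}K_{n,P}(\eta;V,\dots,V)=\sS_P(V;w(\eta;V)).
\]
It is field independent, it commutes with the symmetries, and its value at $\varphi=0$ is the integral of a differential polynomial of dimension two.
\end{lemma}

\begin{proof}
In terms of the multilinear components $w_n$, the equation reads
\begin{equation}\label{recursion}
\sT_1\big(w_n(\eta;V_1,\dots,V_n)\big)=K_n(\eta;V_1,\dots,V_n)-\sum_{I\subsetneq\{1,\dots,n\}}\sT\big(V_{I^c},w_{|I|}(\eta;V_I)\big).
\end{equation}
The map $\sT_1=\exp(\hbar\Upsilon_{P-P_g})$ is invertible. Hence $w_n$ is unique, independent of $P$ and covariant.

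Assume the statement below order $n$. By a partition of unity we may work in a chart, where the right hand side of \eqref{recursion} is field independent and admissible. Suppose that the supports have no common point. Refining the partition, we may assume that a non-empty group $V_J$ is supported away from $\eta$ and from the remaining $V_i$. The terms with $I\cap J\neq\emptyset$ vanish by the inductive hypothesis. The others add up to $K_n$, by (b), by Proposition \ref{properties}(2) and by \eqref{recursion} at lower order. Thus Lemma \ref{diagonal} applies. Finally, for $P=P_0$ the map $\sT_1^{-1}$ preserves differential polynomials of dimension two.
\end{proof}

\begin{proposition}\label{AWI}
There are local vector fields $\cW_\sigma=O(\hbar)$ and $\cR_Y=\delta_Y+O(\hbar)$ such that both partition functions in \eqref{Z} satisfy
\begin{equation}\label{wardZ}
\partial_\sigma Z=\dd Z[\cW_\sigma],\qquad \dd Z[\cR_Y]=0 .
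\end{equation}
If $Y$ is a translation or a constant rotation, then $\cR_Y=\delta_Y$.
\end{proposition}

\begin{proof}
\emph{Construction.} The family $K_n=-\hbar\,\partial_\sigma\sT^g_{n,P}$, at fixed $P$, satisfies the hypotheses of Lemma \ref{insertion}, because $\sT^g_P(V_J)$ depends on $g$ only near the supports of the $V_J$. We obtain $\partial_\sigma\sS_P(V)=\dd\sS_P(V)[\cW_\sigma]$.

Next, let $k_P=E_xP-\delta$ and put
\[
\cE_P=\sS_P\Big(V;\int u\cdot Y\Big)\Big|_{u=E\varphi}+\hbar\int_{x'}\frac{\delta}{\delta\varphi^i(x')}\,\sS_P\Big(V;\int k_P(\cdot,x')Y^i\Big).
\]
By the Leibniz rule this family is equivariant. For $P=P_0$ the second term is absent, and
\[
\cE_{P_0}-\sS_{P_0}\Big(V;\int Y\cdot E\varphi\Big)=-\sS_{P_0}\Big(V;\int Y\cdot E(\varphi-\psi)\Big)\Big|_{\psi=\varphi}.
\]
This expression satisfies (a). It satisfies (b) since $E_xP_0(x,x')=0$ for $x\neq x'$, so that $E\psi$ would have no contraction with $V_J$. Lemma \ref{insertion} gives $\cR_Y$ such that $\cE_P=\sS_P(V;\cR_Y)$.

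By Proposition \ref{properties}(4), $\cW_\sigma$ and $\cR_Y$ contain no negative power of $\hbar$, and $\cW_\sigma=O(\hbar)$. Since $E\varphi=\cS'(\varphi_V)$ for $P=P_0$, Equation \eqref{tree} yields $\cR_Y=\delta_Y+O(\hbar)$.

\emph{Locality.} For $\ell=\int u\cdot\varphi$, Proposition \ref{properties}(3) gives
\[
\sS_P(V+\ell;F)(\varphi)=e^{(\frac12\langle u,Pu\rangle-\ell(\varphi))/\hbar}\,\sS_P(V;F)(\varphi-Pu).
\]
By uniqueness, $\cW_\sigma$ and $\cR_Y-\delta_Y$ do not change when a linear or a constant term is added to $V$. As $\cS(\varphi+\cdot)$ differs from $\cS_0+V(\varphi+\cdot)$ by such terms, field independence implies condition (i) of Definition \ref{local}.

\emph{Proof of \eqref{wardZ}.} For $Z_0$ it suffices to notice that $\cE_{P_0}(0)=0$. For $Z$, the kernel $k_{P_g}(x,x')=k_g(x)$ does not depend on $x'$. Hence $\cE_{P_g}(y)$ is a divergence in $y$. The same is true for the contribution of $\partial_\sigma P_g=-\frac12(\sigma\otimes1+1\otimes\sigma)$. Both integrate to zero.

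\emph{Special vector fields.} Write $\sS=\sS_P(V)$, and let $D_\psi$ be the derivative in the direction $\psi$. If $Y$ is a translation, in a chart Proposition \ref{properties}(3) gives
\[
\sS_{P_0}\Big(V;\int Y\cdot E\varphi\Big)=\cE_{P_0}+\hbar D_Y\sS=\cE_{P_0}-\sS_{P_0}(V;\delta_YV),
\]
that is, $\cR_Y=\delta_Y$.

If $Y=cy$, we take $P=P_g$ and use $\sS_P(V;\int u\cdot c\varphi)=(\int u\cdot c\varphi)\sS-\hbar D_{cPu}\sS$. By \eqref{Pg}, $PE\varphi=\varphi+\varphi_k$ with $\varphi_k=\int k_g\varphi$, and $Pk_g$ is constant. The first term of $\cE_P$ is thus $-\hbar D_{c\varphi}\sS-\hbar D_{c\varphi_k}\sS$. The second is $\hbar D_{c\varphi_k}\sS$, because $c$ is antisymmetric. By $O(N)$ covariance their sum is $\sS_P(V;\delta_YV)$. Since $\delta_Y\cS_0=0$, again $\cR_Y=\delta_Y$.
\end{proof}

\section{Covariance on the Target and the Beta Function}\label{Covariance}

Our next goal is to remove the anomaly $\cR_Y-\delta_Y$ by a finite local renormalization.

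In \eqref{action}, the terms other than $G$ are the pull-back of a two-form $\omega$ on $\Sigma\times\R^N$. Modulo constants, the functional $\cS$ is equivalent to the pair $(G,\dd\omega)$. By the radial homotopy formula, it has a unique Lagrangian in \emph{radial gauge},
\[
B_{ij}y^j=0,\qquad A_iy^i=0,\qquad U(x,0)=0 .
\]
The Taylor coefficients of this Lagrangian are differential polynomials in the original ones, with the correct dimension and weight. The linear coefficient of $U$ is then $j=\cS'(0)$. We call $\cN=\{j=0\}$ the \emph{on-shell locus}. It is preserved by $\delta_Y$ if $Y(x,0)=0$.

\begin{lemma}\label{onshell}
Let $\cZ-\Id=O(\hbar)$ be local and vanish at $\cS_0$.
\begin{enumerate}
\item If a local vector field $w=\hbar^nw_n+O(\hbar^{n+1})$ annihilates $Z_0\circ\cZ$ in every chart, then $w_n(\cS)(0)=0$ on $\cN$.
\item If $w_n(\cS)(0)=0$ on $\cN$, then $w_n(\cS)=\delta_{Y'}\cS$ for a unique $Y'$ which is a function of dimension zero of the Taylor coefficients at $(x,y)$.
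\end{enumerate}
\end{lemma}

\begin{proof}
On $\cN$, for $\varphi=0$, one has $\varphi_V=0$. Hence (1) is the leading order of \eqref{tree}. In radial gauge $j$ has dimension two, so $w_n(\cS)(0)$ is the sum of a term without $j$ and of $\int j\cdot Y'$, with $Y'$ of dimension zero. Under the hypothesis of (2) the first term vanishes. Condition (i) of Definition \ref{local} concludes the proof.
\end{proof}

\subsection{Existence of a Covariant Prescription}

The next lemma is a cohomological statement of a familiar type \cite{BBH00}, which we prove directly.

\begin{lemma}\label{cocycle}
Let $a(Y;\cS)$ be defined for $\cS\in\cN$ and $Y(x,0)=0$. Assume that it is linear in $Y$ and obeys conditions (ii) and (iii) of Definition \ref{local}. Assume that it vanishes on constant rotations and that
\begin{equation}\label{WZ}
\delta_Ya(Y')-\delta_{Y'}a(Y)=a([Y,Y']).
\end{equation}
Then $a(Y)=\delta_Yz$ on $\cN$, where $z$ obeys (ii) and (iii) and its integrand vanishes at $\cS_0$.
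\end{lemma}

\begin{proof}
\emph{Step 1: reduction to rotations.} We consider formal diffeomorphisms $\chi(x,\cdot)$ of $\R^N$ which fix the origin, acting by $\cS\mapsto\cS\circ\chi$. For a family $\chi_s$, the generator $Y_s$ is defined by $\partial_s\chi_s=D\chi_s\,Y_s$, so that $\partial_s(\cS\circ\chi_s)=\delta_{Y_s}(\cS\circ\chi_s)$. For a family with two parameters, \eqref{WZ} and the Maurer--Cartan equation give
\begin{equation}\label{closed}
\partial_s\,a(Y_u;\cS\circ\chi_{s,u})=\partial_u\,a(Y_s;\cS\circ\chi_{s,u}).
\end{equation}

Let $\chi^\cS(x,y)=\exp\big(G(x,0)^{-1/2}y\big)$, where $\exp$ is the exponential map of $G(x,\cdot)$ at the origin. Its Taylor coefficients are functions of dimension zero of those of $G$. The action $\cS^\flat=\cS\circ\chi^\cS$ is in normal coordinates, that is, $G_{ij}y^j=y^i$. Put
\[
\chi^\cS_s=(1-s)\,\mathrm{id}+s\chi^\cS,\qquad z_1(\cS)=-\int_0^1a(Y_s;\cS\circ\chi^\cS_s)\,\dd s .
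\]
Let $\psi_u$ be the flow of $Y$ and let $\cS_u=\cS\circ\psi_u$. Two systems of normal coordinates differ by a rotation, so $\psi_u\circ\chi^{\cS_u}=\chi^\cS\circ O_u$ for some rotations $O_u(x)$. Set $c(x)=\partial_uO_u(x)|_{u=0}$. We apply \eqref{closed} to $\psi_u\circ\chi_s^{\cS_u}$ and integrate in $s$, obtaining
\[
a(Y;\cS)=\delta_Yz_1(\cS)+a(c;\cS^\flat).
\]
Moreover the variation of $\cS^\flat$ along $Y$ is $\delta_c\cS^\flat$. It is thus enough to find $z_2$ such that $a(c;\cS^\flat)=\delta_cz_2(\cS^\flat)$ for all $c\in C^\infty(\Sigma;\mathfrak{so}(N))$.

\emph{Step 2: rotations.} In radial gauge, $\cS^\flat$ can be written uniquely in the form \eqref{action} with $\dd\varphi$ replaced by $\dd\varphi+\alpha\varphi$ and with coefficients $(e,A',U')$, where $\alpha$ is an $\mathfrak{so}(N)$-valued one-form and $A'=O(y^2)$. Under $\delta_c$ the form $\alpha$ transforms as a connection. The Taylor coefficients of $e$, $A'$, $U'$ range freely over representations of $O(N)$ and transform linearly. We call $\mathbf e$ those of $e$.

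Write $a(c)=\int\langle c,\mathfrak a\rangle$. The density $\mathfrak a$ is M\"obius covariant and has dimension two. Evaluating it in a chart in which $\dd\tau$ vanishes at the given point, we find $\mathfrak a=k(\mathbf e)R_g\mu_g+\mathfrak a_0$, with $\mathfrak a_0$ independent of $\tau$.

Since $a$ vanishes on constant rotations, $\int\mathfrak a=0$ identically. Varying $g$ shows that $k$ is constant, hence zero, as $\mathfrak{so}(N)$ has no non-zero $O(N)$-invariant element. By the algebraic Poincar\'e lemma $\mathfrak a_0$ is the divergence of a current of dimension one, which we make covariant by averaging. Therefore
\[
a(c)=\int\sM(\dd c,\alpha)+\int\dd c\cdot J,\qquad \sM(\alpha,\alpha')=M_{ab}(\mathbf e)\,\alpha^a\cdot\alpha'^b+M'_{ab}(\mathbf e)\,\alpha^a\wedge\alpha'^b .
\]
Here $J$ is linear in $A'$ and in the covariant derivatives of $\mathbf e$, so it is gauge covariant.

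The last integral equals $\delta_c\int\alpha\cdot J$. The symmetric part of $\sM$ contributes $\delta_c\frac12\int\sM(\alpha,\alpha)$. Subtracting these terms, we may assume that $J=0$ and that $\sM$ is antisymmetric. At $\alpha=0$, Equation \eqref{WZ} then says that $\int\sM(\dd c,\dd c')=0$ for all $c$, $c'$ and $\mathbf e$. This forces $M$ to vanish and $M'$ to be constant. Finally, covariance under the reflection of $\Sigma$ makes $M'$ odd in $B$. Hence $M'=0$.
\end{proof}

\begin{theorem}\label{covariant}
There is a map $\cZ=\Id+O(\hbar)$, with $\cZ-\Id$ local and vanishing at $\cS_0$, such that $Z\circ\cZ$ and $Z_0\circ\cZ$ are annihilated by $\delta_Y$ for every $Y$.
\end{theorem}

\begin{proof}
Assume that we have a map $\cZ$ and local vector fields $\cR_Y=\delta_Y+\hbar^n\Delta_Y+O(\hbar^{n+1})$ which annihilate both $Z\circ\cZ$ and $Z_0\circ\cZ$. Assume also that $\cR_Y=\delta_Y$ for translations and constant rotations. For $n=1$ and $\cZ=\Id$ this is Proposition \ref{AWI}.

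The local vector field $[\cR_Y,\cR_{Y'}]-\cR_{[Y,Y']}$ annihilates $Z_0\circ\cZ$. By Lemma \ref{onshell}(1), its coefficient of order $\hbar^n$ vanishes on $\cN$ at $\varphi=0$. For vector fields vanishing at the origin, this is \eqref{WZ} for $a(Y;\cS)=\Delta_Y(\cS)(0)$.

Let $z$ be given by Lemma \ref{cocycle}. We extend it off $\cN$ by making it independent of $j$, and then to a local vector field by condition (i). We replace $\cZ$ with $\cZ\circ(\Id+\hbar^nz)$ and pull back the $\cR_Y$. This replaces $\Delta_Y$ with $\Delta_Y-[\delta_Y,z]$. Translations and constant rotations are not affected, since $z$ commutes with them.

Every $Y$ is the sum of a translation and of a vector field vanishing at the origin. Thus the new $\Delta_Y(\cS)(0)$ vanishes on $\cN$ for all $Y$, and $\Delta_Y=\delta_{Y'}$ by Lemma \ref{onshell}(2). The vector fields $\cR_Y-\hbar^n\cR_{Y'}$ satisfy the inductive hypothesis at order $n+1$. The procedure converges in the $\hbar$-adic topology.
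\end{proof}

From now on $Z$ and $Z_0$ stand for $Z\circ\cZ$ and $Z_0\circ\cZ$.

\subsection{The Weyl Anomaly}

\begin{proposition}\label{Theta}
There is a unique Lagrangian $\Theta=\Theta(g,\cS)=O(\hbar)$ such that $\int\sigma\Theta$ is a local vector field and both partition functions satisfy
\begin{equation}\label{localRG}
\partial_\sigma Z=\dd Z\Big[\int\sigma\Theta\Big].
\end{equation}
It is covariant under diffeomorphisms of the target. Its components have the form
\begin{equation}\label{components}
\Theta^e=-\beta(e),\qquad \Theta^U=\gamma(e)U+(\text{terms without }U),
\end{equation}
while $\Theta^A$ does not contain $U$. Here $\beta$ and the differential operator $\gamma$ are natural series in $(G,H)$, with no derivatives in $x$.
\end{proposition}

\begin{proof}
By the chain rule, the first identity in \eqref{wardZ} holds with $\cW_\sigma$ replaced by the local vector field $D\cZ^{-1}(\cW_\sigma\circ\cZ+\partial_\sigma\cZ)$. We write the latter as $\int\sigma\vartheta$. The density $\vartheta$ contains second derivatives of $\varphi$ only through $\partial\bar\partial\varphi$, and
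\[
\cS'(\varphi)_i=-\tfrac2\pi G_{ij}\,\partial\bar\partial\varphi^j\,\dd^2x+(\text{first order terms}).
\]
Hence $\vartheta=\Theta+v\cdot\cS'(\varphi)$, with $\Theta$ of first order. The second term contributes $\delta_{\sigma v}$, which annihilates $Z$. This proves existence.

Suppose that $\Theta'$ is of first order and that $\int\sigma\Theta'$ annihilates $Z_0$. By Lemma \ref{onshell}, the leading coefficient of $\Theta'$ has the form $v\cdot\cS'(\varphi)$. The coefficient of $\partial\bar\partial\varphi$ shows that $v=0$, so $\Theta'=0$. This proves uniqueness.

The commutator $[\delta_Y,\int\sigma\Theta]$ annihilates $Z_0$, because $\delta_Y$ commutes with $\partial_\sigma$. It is again of the form $\int\sigma\Theta'$ with $\Theta'$ of first order. Hence it vanishes, which is the asserted covariance.

The form of the components follows by counting dimensions. Since $\Theta$ depends only on the functional $\cS$, it is invariant under $B\mapsto B+\dd\Lambda$. Naturality follows from Lemma \ref{natural}.
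\end{proof}

\begin{definition}\label{beta}
The series $\beta(G,H)$ in \eqref{components} is the \emph{beta function} of the sigma model.
\end{definition}

For constant $\sigma$, Equation \eqref{localRG} is the Callan--Symanzik equation. It says that multiplying all lengths on $\Sigma$ by $r$ is equivalent to following the flow $r\partial_re=-\beta(e)$, together with a linear flow for the remaining couplings. Covariance under both complex conjugation and the reflection implies that $\beta$ has real coefficients. The same is true of all the natural series below.

\section{The Gradient Formula}\label{Gradient}

In this section we prove Theorem \ref{main}. Let $g$ be the round metric of radius one, and let a bar over a function of $x$ denote its average over $\Sigma$. We regard
\[
Z_r=Z^{r^2g},\qquad Z=Z_1,\qquad \dot Z=r\partial_rZ_r|_{r=1}
\]
as functions of a periodic Lagrangian $L=(e,A,U)$. The density $U$ is kept fixed when $r$ varies.

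\subsection{First Step: The Measure}

We define a distribution $m_L(x)$ on $\Sigma$, with values in the densities on the torus, by
\begin{equation}\label{m}
\dd Z_L[\theta]=-\hbar^{-1}\int_\Sigma\int_{\R^N/\mathbb Z^N}\theta\,m_L\qquad\text{for every variation $\theta$ of $U$}.
\end{equation}
We call \emph{invariant} the Lagrangians $p=(e,0,\hbar t\mu_g/4\pi)$, with $e$ and $t$ independent of $x$. They are the fixed points of $SO(3)$, and $t$ is twice the dilaton. For these, $m_p$ does not depend on $x$.

Consider $Z_r$ and its derivatives at $p$, along $x$-dependent variations of $e$ and $t$. Around a constant map, the interaction is of second order in the fluctuation, up to terms of order $\hbar$. By Proposition \ref{properties}(4) these quantities are therefore power series in $\hbar$. By homogeneity, the coefficient of $\hbar^n$ is the integral over the torus of $e^{-t}$ times an expression with $2n$ derivatives in $y$. All of them are invariant under diffeomorphisms and under $B\mapsto B+\dd\Lambda$. Hence their variational derivatives, and the differential operators which represent their Hessians, are natural by Lemma \ref{natural}.

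A natural scalar without derivatives is a constant, and $Z_r(\cS_0)=1$. It follows that
\begin{equation}\label{leading}
Z_r(p)=\int e^{-t}\mu_G+O(\hbar),\qquad m_p=e^{-t}\mu_G\,(1+O(\hbar)).
\end{equation}
Writing $m_p=e^{-f}\mu_G$, the relation $f=t+O(\hbar)$ can be inverted order by order by natural expressions. We use $(e,m)$ as coordinates on the invariant Lagrangians and set
\[
\Psi(e,m)=\dot Z(p)=O(\hbar).
\]

Fix a first spherical harmonic $\sigma$, so that $-\Box\sigma=2\sigma\mu_g$. Let $h$ be an $x$-independent variation of $e$. By $SO(3)$ covariance the derivative of $m_L$ along $\sigma h$ is
\begin{equation}\label{nu}
Dm_p[\sigma h]=\sigma\,\nu(h)
\end{equation}
for a natural operator $\nu$. We put $\hat h=(h,\nu(h))$, which is a variation of $(e,m)$.

Adding a constant multiple of $\sigma\mu_g$ to $U$ does not change the action. Hence $\nu(h)$ has total mass zero for every $h$. In other words the adjoint of $\nu$ annihilates constants, so it factors through the differential. Taking adjoints again,
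\begin{equation}\label{Yh}
\nu(h)=\Lie_{Y(h)}m
\end{equation}
for a natural operator $h\mapsto Y(h)$. Since the term of order zero of $\nu$ contains no derivatives, $Y(h)=O(\hbar)$.

\subsection{Second Step: The Conformal Ward Identity}

The vector field $\xi=-\nabla\sigma$ is conformal, with $\Lie_\xi g=2\sigma g$. By M\"obius covariance and by \eqref{localRG}, $Z_r$ is annihilated by $\Lie_\xi L+\sigma\Theta(L)$. The key point is that $\Theta$ does not depend on $r$, by Lemma \ref{diagonal}. Hence the same vector field annihilates both $Z$ and $\dot Z$.

We simplify it at a given invariant Lagrangian $p=(e_p,0,\hbar t\mu_g/4\pi)$. By $SO(3)$ invariance, $\Theta^A(p)=0$ and $\Theta^U(p)=\vartheta_0\mu_g/4\pi$. Here $\vartheta_0$ is a natural scalar, whose term of order $\hbar$ is constant.

Let $\Omega$ be a function on the torus and let $v=\nabla\Omega$. Up to total derivatives, $\delta_{\sigma v}p$ has $e$-component $\sigma(\Lie_vG+\iota_vH)$, and its remaining part is
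\[
\frac1{4\pi}\int\Big(2\,\dd\sigma\cdot\dd(\Omega\circ\varphi)+\hbar\,\sigma\,(vt)(\varphi)\,\mu_g\Big)=\frac1{4\pi}\int\sigma\,\big(4\Omega+\hbar\,vt\big)(\varphi)\,\mu_g .
\]
We choose $\Omega$ to be the solution of
\[
4\Omega+\hbar\,\nabla\Omega\cdot\nabla t+2\hbar t+\vartheta_0=0,
\]
which is obtained by iteration in $\hbar$. The vector field $v=-\frac\hbar2\nabla f+O(\hbar^2)$ is natural. We set
\begin{equation}\label{betabar}
\tilde\beta=\beta-\Lie_vG-\iota_vH .
\end{equation}
With this choice, there is a Lagrangian $L_0$ with vanishing action such that
\begin{equation}\label{U}
\cU(L)=\Lie_\xi L+\sigma\Theta(L)+\delta_{\sigma v}L+L_0\qquad\text{satisfies}\qquad\cU(p)=(-\sigma\tilde\beta,0,0).
\end{equation}
The $e$-component of $L_0$ is $-\sigma\,\dd\Lambda$, with $\Lambda=\iota_vB_p$. In what follows $v$, $\Lambda$ and $L_0$ are kept fixed while $L$ varies. By Theorem \ref{covariant},
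\begin{equation}\label{UZ}
\dd Z[\cU]=\dd\dot Z[\cU]=0 .
\end{equation}

We know little about the $U$-component of $\cU$, and we now avoid it. By \eqref{components}, only this component depends on $U$, and it does so through the linear term $\Lie_\xi U+\sigma(\gamma(e)U+vU)$. Differentiating $\dd Z[\cU]=0$ with respect to $U$ and using \eqref{m}, we find that along $\cU$ the pair $(e(x),m_L(x))$ changes by
\begin{equation}\label{em}
\xi(e,m)+\sigma\,\mathbf b(e,m),\qquad \mathbf b=\mathbf b_0+(\Lie_ve-\dd\Lambda,\ \Lie_vm),\qquad\mathbf b_0=\big(-\beta(e),\,-\gamma(e)^*m\big).
\end{equation}
Here $\xi$ acts as a derivative in $x$, while $\mathbf b$ is evaluated pointwise in $x$. All the inhomogeneous terms have disappeared. Comparing \eqref{em} at $p$ with \eqref{nu} and \eqref{U} gives
\begin{equation}\label{bp}
\mathbf b(e_p,m_p)=-\hat{\tilde\beta}.
\end{equation}

\subsection{Third Step: Differentiation along the First Harmonic}

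Consider the function
\[
\Xi(L)=\dot Z(L)-\Psi(\bar e,\overline{m_L}).
\]
It vanishes on the invariant Lagrangians. Its differential at $p$ is $SO(3)$-invariant, so it vanishes on $A$ and depends only on the averages of the variations of $e$ and $U$. Therefore $\dd\Xi_p=0$. We define the natural, symmetric bilinear form
\[
\sK(h,h')=\Hess\Xi_p(\sigma h,\sigma h')\big/\,\overline{\sigma^2}.
\]

By \eqref{UZ} and \eqref{em},
\[
\dd\Xi_L[\cU(L)]=-\dd\Psi_{(\bar e,\overline{m_L})}\Big[\,\overline{\xi(e,m_L)+\sigma\,\mathbf b(e,m_L)}\,\Big].
\]
We differentiate this identity at $p$ in the direction $\sigma h$. On the left we use $\dd\Xi_p=0$ and \eqref{U}. On the right, the average in brackets vanishes at $p$, the pair $(e,m_L)$ varies by $\sigma\hat h$, and $\overline{\xi\sigma}=-2\,\overline{\sigma^2}$. The outcome is
\begin{equation}\label{key}
\sK(h,\tilde\beta)=\dd\Psi\big[-2\hat h+D\mathbf b\,\hat h\big].
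\end{equation}
Since $\Psi$ is gauge invariant, $\dd\Psi[\mathbf b]=\dd\Psi[\mathbf b_0]$ identically. Thus the natural functional
\[
\cA(e,m)=2\Psi-\dd\Psi[\mathbf b_0]
\]
satisfies $\dd\cA[\hat h]=2\,\dd\Psi[\hat h]-\Hess\Psi(\hat h,\mathbf b)-\dd\Psi[D\mathbf b\,\hat h]$. Combining this with \eqref{key} and \eqref{bp},
\begin{equation}\label{symmetric}
\dd\cA[\hat h]=\Hess\Psi(\hat h,\hat{\tilde\beta})-\sK(h,\tilde\beta)=:\int\langle h,\kappa_0\tilde\beta\rangle\,\dd m .
\end{equation}
The operator $\kappa_0$ represents the bilinear form $\Hess\Psi(\hat h,\hat h')-\sK(h,h')$. Hence it is natural and symmetric.

It remains to pass to variations at fixed $m$. Let
\[
Qh=h-\Lie_{Y(h)}G-\iota_{Y(h)}H .
\]
This natural operator equals $\Id+O(\hbar)$, so it has a natural inverse. By \eqref{Yh}, $\hat h$ differs from $(Qh,0)$ by a gauge transformation of $(e,m)$, under which $\cA$ is invariant. We set
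\[
\sB=Q\tilde\beta,\qquad\kappa=(Q^{-1})^*\kappa_0\,Q^{-1},\qquad\cF=-\cA/\hbar,\qquad W=-v-Y(\tilde\beta).
\]
Then $\sB=\beta+\Lie_WG+\iota_WH$ and $W=\frac\hbar2\nabla f+O(\hbar^2)$. The operator $\kappa$ is symmetric, and \eqref{symmetric} becomes \eqref{gradient}.

Adding a constant to $t$ shows that $\cF$ is homogeneous of degree one in $m$. Hence $\cF=\int(\delta\cF/\delta m)\,\dd m$ has a natural integrand. By Lemma \ref{natural}, Equation \eqref{gradient} and the symmetry of $\kappa$ hold on every manifold.

\subsection{Fourth Step: The Leading Order}

Since $\Psi=O(\hbar)$, the term of order zero of $\kappa$ is that of $-\Hess\dot Z(\sigma h,\sigma h')/\overline{\sigma^2}$. It contains no derivatives, so it can be computed at $\cS_0$ for constant $h$ and $h'$. At this order the counterterms in $\cZ$ are constant functionals which do not depend on $r$. Only the graph with two vertices and two edges contributes. Off the diagonal its kernel is
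\[
\frac{\langle h,h'\rangle}{\pi^2}\,\big|\partial_x\partial_{x'}P_g\big|^2=\frac{\langle h,h'\rangle}{4\pi^2\,|x-x'|^4}.
\]
By Lemma \ref{diagonal}, its renormalization differs from the finite part at $s=0$ of the same kernel times $q_{r^2g}^s=r^{2s}q_g^s$ by a term which does not depend on $r$. The distribution $|x|^{2s-4}$ has a simple pole at $s=0$, with residue $\frac\pi4\Box\delta$. Hence
\[
\Hess\dot Z(\sigma h,\sigma h')=\frac{\langle h,h'\rangle}{4\pi^2}\cdot\frac\pi2\int_\Sigma\sigma\,\Box\sigma+O(\hbar)=-\langle h,h'\rangle\,\overline{\sigma^2}+O(\hbar).
\]
This shows that $\kappa=\Id+O(\hbar)$.

The term of order zero of $\cF$ is natural and has two derivatives. After an integration by parts it equals $\int(a_1R+a_2|\nabla f|^2+a_3|H|^2)\dd m$. If $\beta=\hbar\beta_1+O(\hbar^2)$, Equation \eqref{gradient} says that its gradient at fixed $m$ is
\[
-\big(\beta_1(G,H)+\nabla\nabla f+\tfrac12\iota_{\nabla f}H\big).
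\]
A direct variation, with $\delta f=\frac12\operatorname{tr}h$, shows that the terms of the gradient which contain $f$ are
\[
-a_1\nabla\nabla f+(a_1-a_2)\big(\nabla f\otimes\nabla f-(|\nabla f|^2-\Delta f)G\big)+6a_3\,\iota_{\nabla f}H .
\]
As $\beta_1$ does not depend on $f$, we get $a_1=a_2=1$ and $a_3=-\frac1{12}$, the last condition being void if $N=2$. Thus $\cF=\cF_0+O(\hbar)$, and \eqref{dF0} gives the stated form of $\beta_1$. This completes the proof of Theorem \ref{main}.\hfill$\square$

\begin{remark}
The last step offers two checks. First, it recovers the known one-loop beta function, which was not used as an input. Second, it gives $\dot Z=-\frac\hbar2\cF_0+O(\hbar^2)$. Restoring the free partition function $r^{N/3}$, the central charge of a homogeneous background is $N-\frac32\hbar(R-\frac1{12}|H|^2)+O(\hbar^2)$. For the three-sphere at level $k$ one has $\hbar R=6/k$ and $\hbar|H|^2=24/k$. The result is $3-6/k$, in agreement with the exact value $3k/(k+2)$.
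\end{remark}

\begin{remark}
The gradient property is stable under the usual changes of scheme. Let $e'=e+O(\hbar)$ be a natural redefinition with differential $\mathsf D$, and let $\beta'$ equal $\mathsf D\beta$ up to a natural pure gauge term. Set $\cF'(e',m)=\cF(e,m)$, $\sB'=\mathsf D\sB$ and $\kappa'=(\mathsf D^{-1})^*\kappa\mathsf D^{-1}$. Since $\mathsf D$ preserves pure gauge variations, $\sB'-\beta'$ is pure gauge, and \eqref{gradient} holds for the primed quantities. Minimal subtraction in dimensional regularization is expected to be related to our prescription in this way, but we do not prove it here.
\end{remark}

\section{Perelman's Entropy at All Orders}\label{Entropy}

Theorem \ref{main} says that, for any fixed measure $m$, the flow $r\partial_re=-\sB$ is the gradient flow of $\hbar\cF$ for the metric $\int\langle h,\kappa h'\rangle\dd m$. This flow differs from the renormalization group flow only by a gauge transformation. In this section we draw some consequences.

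The target $X$ is closed and connected. The backgrounds may be formal power series in $\hbar$ whose leading term is Riemannian. A real series is called positive if its first non-zero coefficient is positive. Since $\kappa=\Id+O(\hbar)$, the series $\int\langle h,\kappa h\rangle\dd m$ is positive for every $h\neq0$.

\begin{corollary}\label{lambda}
For every $(G,H)$ there is a unique formal measure $m_*$ of mass one at which $\cF$ is stationary among the measures of mass one. The functional $\lambda(G,H)=\cF(G,H,m_*)$ is gauge invariant, and its leading term is the lowest eigenvalue of $-4\Delta+R-\frac1{12}|H|^2$. With $\sB$ and $\kappa$ evaluated at $m_*$,
\[
\hbar\,\delta_h\lambda=-\int_X\langle h,\kappa\sB\rangle\,\dd m_* .
\]
In particular, along the renormalization group flow $r\partial_re=-\beta$,
\begin{equation}\label{monotone}
\hbar\,r\partial_r\lambda=\int_X\langle\sB,\kappa\sB\rangle\,\dd m_*\ \geq0,
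\end{equation}
with equality if and only if $\sB=0$.
\end{corollary}

\begin{proof}
In terms of $u=e^{-f/2}$, the functional $\cF_0$ is the quadratic form of the stated Schr\"odinger operator. Its only positive normalized eigenfunction is the ground state, which is simple. The linearized stationarity equation is therefore uniquely solvable in $C^\infty(X)$, and it determines $m_*$ order by order. By uniqueness $\lambda$ is gauge invariant. By stationarity the variation of $m_*$ does not contribute to $\delta_h\lambda$, so \eqref{gradient} applies. Finally, $\beta-\sB$ is pure gauge, which gives \eqref{monotone}.
\end{proof}

\begin{corollary}
The following statements hold at all orders.
\begin{enumerate}
\item If $\beta(G,H)$ is pure gauge, then $\sB(G,H,m_*)=0$.
\item A background satisfies $\sB=0$ if and only if, for some constant $c$, it is a critical point of $\cF-c\int_X\dd m$ with respect to both $e$ and $m$.
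\item At such a background, the linearization of $\sB$ at fixed $m$ is symmetric for the positive product $\int_X\langle h,\kappa h'\rangle\dd m$. In particular its eigenvalues are real.
\end{enumerate}
\end{corollary}

\begin{proof}
In (1), the left hand side of \eqref{monotone} vanishes by gauge invariance.

In (2), since $\kappa$ is invertible, $\sB=0$ is equivalent to stationarity in $e$. In that case invariance under diffeomorphisms gives $\int(\delta\cF/\delta m)\,\Lie_Ym=0$ for every $Y$. Hence $\delta\cF/\delta m$ is constant.

Differentiating \eqref{gradient} at a zero of $\sB$ gives $\int\langle h,\kappa\,D\sB\,h'\rangle\dd m=-\hbar\Hess\cF(h,h')$, which proves (3).
\end{proof}

By \eqref{U}, the equation $\sB=0$ expresses the conformal invariance of the model on the sphere. Thus item (1) says that scale invariance implies conformal invariance, as argued in \cite{PW24}. Item (2) contains the constancy of the central charge found in \cite{CP87}, and it provides an action principle for the conformal backgrounds. Item (3) is where the symmetry of $\kappa$ is essential.

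\appendix

\section{Analytic Regularization}\label{Evaluator}

We use the following theorem \cite{Ber72,Sab87}. Let $p_1,\dots,p_k$ be non-zero, non-negative polynomials on $\R^n$. Then there are a non-zero polynomial $b(s)$ and a differential operator $\mathcal D(s)$, with coefficients polynomial in $x$ and $s$, such that
\[
b(s)\prod_ap_a^{s_a}=\mathcal D(s)\prod_ap_a^{s_a+1}.
\]
By iteration, $\prod_ap_a^{s_a}$ extends meromorphically to $\mathbb C^k$. Near any point it has the form $u(s)/\tilde b(s)$, where $u$ is holomorphic with values in the distributions and $\tilde b$ is a polynomial.

Take for $p_a$ the functions $|x_i-x_j|^2$. In a chart, the amplitudes of Definition \ref{T} are obtained from these distributions by integer shifts of $s$, by multiplication with functions which are smooth in $x$ and holomorphic in $s$, and by derivatives in $s$. Hence they have the same form. On $\Sigma$ one uses a partition of unity.

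Following Speer \cite{Spe69}, for such a germ at $s=0$ we take the constant term of the Laurent expansion in one variable after the other, and we average over the orderings of the variables. We call the result $\ev(u/\tilde b)$. The map $\ev$ has the following properties.
\begin{itemize}
\item It is linear, and it equals the value at $s=0$ on holomorphic germs.
\item For fixed $\tilde b$, it is a finite linear combination of Taylor coefficients of $u$.
\item It is multiplicative on germs which depend on disjoint sets of variables.
\end{itemize}
The last property holds for each ordering separately. It survives the average because a uniformly random ordering induces independent uniform orderings on disjoint sets.

\section{Natural Tensors}

\begin{lemma}\label{natural}
Let $a$ be a tensor-valued function of the jet of $(e,t)$ at a point of $\R^N$, possibly multilinear in the jets of further tensors. Assume that it has a fixed total number of derivatives, and that it is a formal power series in $e-\delta$ and a polynomial in the derivatives of $e$ and $t$. Assume that it is $O(N)$-equivariant, covariant under infinitesimal diffeomorphisms, and invariant under $B\mapsto B+\dd\Lambda$. Then $a$ is the expansion of a natural tensor in $(G,H,t)$. A natural tensor which vanishes for all formal perturbations of the flat torus vanishes on every $N$-manifold.
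\end{lemma}

\begin{proof}
Integrating infinitesimal covariance along the path $\chi_s^\cS$ of Lemma \ref{cocycle}, we see that $a$ is determined by its value in normal coordinates, with $B$ in radial gauge. There $e=\delta$ at the given point, so $a$ is a polynomial in the jets. These are in turn universal polynomials in the covariant derivatives of the curvature, of $H$ and of $t$. By Weyl's theorem on the invariants of $O(N)$, $a$ is a linear combination of contractions, as in \cite{ABP73}. For the last statement, a natural tensor is a polynomial in the jets in these coordinates, and every finite jet is realized by periodic data.
\end{proof}

\end{document}
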